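# Commuting Jordan types are universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** To any finite system of polynomial equations with integer coefficients we attach, in polynomial time, two partitions. They are the Jordan types of two commuting nilpotent matrices over an infinite field exactly when the system has a solution in that field. Hence commutation of Jordan types depends on the characteristic, even over algebraically closed fields. Deciding it over $\mathbb Q$ is equivalent to Hilbert's tenth problem over $\mathbb Q$. We also show that deciding it is NP-hard over every field.

## 1. Introduction

Partitions $P,Q$ of $N$ *commute over* a field $k$ if there are commuting nilpotent $N\times N$ matrices over $k$ with Jordan types $P$ and $Q$. The basic problem of the subject is to determine which pairs commute.

**Previous results.** The largest partition commuting with a given $P$ is now well understood. Oblak [O1] found its largest part and Khatami [Kh] its smallest part. Basili [B] proved Oblak's algorithm for all of its parts. Irving, Košir and Mastnak [IKM] proved the Box Conjecture, which describes all $P$ with a given largest partner.

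The full problem has been solved only for special families. These include pairs of two-part partitions [O2, BW], the partners of $(m,m)$ (see [Ko]), and the partners of a hook [KK]. Britnell and Wildon [BW] found pairs that commute over some finite fields but not over others. Košir's 2026 survey [Ko] describes the state of the problem. I know of no earlier hardness theorem, and of no earlier example of dependence on an infinite ground field. Classifying commuting pairs up to similarity is wild [GP], but this does not address the existence of a pair with given types.

**New results.**

**Theorem 1.** *There is a polynomial-time algorithm which, given a finite system $\mathcal S$ of polynomial equations with integer coefficients, returns partitions $P,Q$ of a polynomially bounded integer $N$ with the following property. For every field $k$ with more than $N$ elements, in particular for every infinite field,*
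$$P\text{ and }Q\text{ commute over }k\iff \mathcal S\text{ has a solution in }k.$$
*The implication $\Rightarrow$ holds over every field.*

**Theorem 2.** *Over every field, deciding whether two partitions of $N$ commute is NP-hard, even with $N$ written in unary. Over each finite field it is NP-complete.*

**Corollary 3.**

1. *Over every field $k$, deciding commutation is polynomial-time equivalent to deciding whether integer polynomial systems are solvable in $k$. Over $\mathbb R$ it is complete for the existential theory of the reals. Over $\mathbb Q$ it is equivalent to Hilbert's tenth problem over $\mathbb Q$.*
2. *For each finite set $\Pi$ of primes, some pair commutes over an infinite field exactly when its characteristic is in $\Pi$. Another pair commutes exactly when the characteristic is not in $\Pi$.*
3. *For each $f\in\mathbb Z[z]$, some pair commutes over an infinite field exactly when $f$ has a root there. In particular, some pair commutes over $\mathbb C$ but not over $\mathbb R$.*

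*Proof.* With $J_P,J_Q$ the Jordan matrices, commutation is solvability of the system $gh=1$, $[J_P,\,gJ_Qh]=0$. So (1) follows from the two theorems. For (2) and (3), apply Theorem 1 to $\prod_{p\in\Pi}p=0$, to $z\prod_{p\in\Pi}p=1$, and to $f(z)=0$. ∎

The recent preprint [OA] states that no algorithm decides whether an integer polynomial has a rational zero. Granting that result, **no algorithm decides whether two Jordan types commute over $\mathbb Q$.** Nothing else here depends on [OA].

**Method.** When both matrices have few blocks, all very long, the pair is glued from modules on plane curve germs. The coarse block lengths determine the Newton polygons of the germs, and the exact lengths determine how much gluing occurs (§3). We choose the lengths to force congruences between the equations of the germs (§6). These congruences encode point–line incidences, and hence arbitrary equations. The last step is von Staudt's classical construction, as used in Mnëv's universality theorem [M].

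**Conventions.** Put $R=k[[x,y]]$, with maximal ideal $\mathfrak m$, and $K=k((x))$. A commuting nilpotent pair is the same as an $R$-module of finite length. Such a module has an *$x$-type* and a *$y$-type*. A Jordan type $(\lambda_i)$ is determined by its rank function $\nu\mapsto\sum_i(\lambda_i-\nu)_+$. We write $[c]^j$ for the partition of $c$ into $j$ parts differing by at most one.

Each reduction starts from an instance of size $n$ and uses an integer scale $T$. **The symbol $O(1)$ denotes a quantity bounded by a fixed polynomial in $n$, independently of $T$, the field, and the module or solution considered.** We assume that $T$ exceeds finitely many such bounds. Thus $T$ can be taken to be a fixed polynomial in $n$.

## 2. Two lemmas on lattices

A *lattice* in a finite-dimensional $K$-space $V$ is a finitely generated $k[[x]]$-submodule that spans $V$. For lattices $\Gamma,\Delta$ put
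$$[\Gamma:\Delta]=\dim_k\Gamma/(\Gamma\cap\Delta)-\dim_k\Delta/(\Gamma\cap\Delta).$$
Write $\Gamma\approx\Delta$ if $x^C\Gamma\subset\Delta$ and $x^C\Delta\subset\Gamma$ for some $C=O(1)$. Replacing two lattices by $\approx$-equivalent ones changes $[\Gamma:\Gamma\cap\Delta]$, and the exponents of their relative elementary divisors, by $O(1)$. For real $c$, $x^c$ means $x^{\lfloor c\rfloor}$.

An operator, or a monic polynomial, is *pure of slope $s$* if all its eigenvalues, or roots, have $x$-adic valuation $s$.

**Lemma 2.1.** *Let $y$ be pure of slope $s>0$ on $V$ and preserve a lattice $\Gamma$. Suppose $a=\dim V$ and $b=as$ are $O(1)$. Then $y^\nu\Gamma\approx x^{\nu s}\Gamma$, uniformly in $\nu\in\mathbb Z$.*

*Proof.* The characteristic polynomial of $\theta=x^{-b}y^a$ has coefficients in $k[[x]]$ and unit constant term. So every integer power of $\theta$ is a $k[[x]]$-combination of $1,\dots,\theta^{a-1}$, and maps $\Gamma$ into $x^{-ab}\Gamma$. Writing $\nu=ai+j$ with $0\le j<a$ gives $y^\nu\Gamma\subset x^{bi-ab}\Gamma$. Apply this also to $-\nu$. ∎

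For an ordered decomposition $V=\bigoplus V_i$, with projections $\mathrm{pr}_i$, put
$$\mathrm{gr}_i\Gamma=\mathrm{pr}_i(\Gamma\cap V_{\ge i}),\qquad \mathrm{gr}^i\Gamma=\mathrm{pr}_i(\Gamma\cap V_{\le i}).$$
By additivity of length, $\Gamma$ has index zero relative to both $\bigoplus\mathrm{gr}_i\Gamma$ and $\bigoplus\mathrm{gr}^i\Gamma$.

**Lemma 2.2.** *Suppose that, for some $e$, we have $\mathrm{pr}_i\Delta\subset\Gamma$ for $i<e$ and $\mathrm{pr}_i\Gamma\subset\Delta$ for $i>e$. Then*
$$[\Gamma:\Gamma\cap\Delta]=\sum_i[\mathrm{gr}_i\Gamma:\mathrm{gr}_i\Gamma\cap\mathrm{gr}^i\Delta].$$

*Proof.* Write vectors as $z_-+z_e+z_+\in V_{<e}\oplus V_e\oplus V_{>e}$. If such a vector lies in $\Gamma\cap\Delta$, then $z_-\in\Gamma$ and $z_+\in\Delta$. Hence $z_e+z_+\in\Gamma$ and $z_-+z_e\in\Delta$. Conversely, these last two conditions imply $z_+\in\Delta$ and $z_-\in\Gamma$, so the vector lies in $\Gamma\cap\Delta$. This gives an exact sequence
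$$0\to(\Delta\cap V_{<e})\oplus(\Gamma\cap V_{>e})\to\Gamma\cap\Delta\to\mathrm{gr}_e\Gamma\cap\mathrm{gr}^e\Delta\to0.$$
Also $\mathrm{gr}^i\Delta\subset\mathrm{gr}_i\Gamma$ for $i<e$, with the reverse inclusion for $i>e$. So $\Gamma\cap\Delta$ has index zero relative to $\bigoplus(\mathrm{gr}_i\Gamma\cap\mathrm{gr}^i\Delta)$, and the formula follows. ∎

## 3. Modules with few long blocks

### Coarse structure

**Proposition 3.1.** *Let $M$ have $x$-blocks of lengths $Tp_i+O(1)$ for $1\le i\le\alpha$, and $y$-blocks of lengths $Tq_j+O(1)$ for $1\le j\le\beta$. Here $\alpha,\beta,p_i,q_j$ are positive integers, all $O(1)$. Put*
$$\Sigma=\{b/a:1\le a\le\alpha,\ 1\le b\le\beta\}.$$
*Then $M=L/L'$ for $y$-stable lattices in a $K$-space $V$ with an operator $y$. There are a basis $z_1,\dots,z_\alpha$ of $V$ and numbers $\sigma_i\in\Sigma$ such that:*

*(a) The lattice $E=\bigoplus k[[x]]z_i$ is $y$-stable, $L\approx E$, and $L'\approx\bigoplus x^{Tp_i}k[[x]]z_i$. The span $V^s$ of the $z_i$ with $\sigma_i=s$ is $y$-stable and pure of slope $s$.*

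*(b) For every real $\xi>0$,*
$$\sum_{i:\ p_i=\sigma_i\xi}p_i=\xi\cdot\#\{j:q_j=\xi\}.$$

*Proof.* Let $L\to M$ be a minimal free cover over $k[[x]]$, with kernel $L'$. Lift $y$ to $L$ and put $V=L\otimes K$. We have $L'\subset x^{\beta+1}L$ and $\dim L/(yL+L')=\beta$. Hence $x^\beta L\subset yL+x^{\beta+1}L$, and Nakayama's lemma gives $x^\beta L\subset yL$. So $\det y$ has valuation $[L:yL]=\beta$. Also $y$ is nilpotent on $L/xL$.

Factor the characteristic polynomial into pure factors according to its Newton polygon. This gives $V=\bigoplus V^s$, with all slopes in $\Sigma$. The resultant of one factor with the product of the others has valuation at most $\alpha^2\beta$. So $x^{\alpha^2\beta}$ times the projection onto $V^s$ is a polynomial in $y$ over $k[[x]]$. If $L^s,L'^s$ are the projections of $L,L'$, it follows that $L\approx\bigoplus L^s$ and $L'\approx\bigoplus L'^s$. Choose bases of the $L^s$ adapted to the $L'^s$. Comparing elementary divisors gives (a).

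By (a) and Lemma 2.1, the rank of $y^\nu$ on $M$ is
$$[y^\nu L:y^\nu L\cap L']=\sum_i(Tp_i-\sigma_i\nu)_++O(1).$$
It is also $\sum_j(Tq_j-\nu)_++O(1)$. Therefore the piecewise linear function
$$\xi\longmapsto\sum_i(p_i-\sigma_i\xi)_+-\sum_j(q_j-\xi)_+$$
is $O(1)/T$ for all $\xi\ge0$. Its possible breakpoints are positive fractions of size $O(1)$ and denominator at most $\beta$. So they are at least $\beta^{-2}$ from each other and from $0$.

The jump in slope at $\xi$ is $1/\xi$ times the difference of the two sides of (b), and this difference is an integer. If it were nonzero, the second difference at $\xi$ with step $\beta^{-2}$ would have absolute value at least $1/(\xi\beta^2)$. This is impossible for large $T$. ∎

### Exact structure

Fix a finite set of $O(1)$ *strands*. Each strand $e$ has a *type* $(a_e,b_e)$ and a multiplier $\ell_e$, all positive integers of size $O(1)$. Put
$$s_e=b_e/a_e,\qquad p_e=b_e\ell_e,\qquad q_e=a_e\ell_e,\qquad\alpha=\sum a_e,\qquad\beta=\sum b_e.$$
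We assume that the strands are *separated*: $p_e/q_{e'}\notin\Sigma$ whenever $e\ne e'$. Then the $p_e$ are distinct, and so are the $q_e$. The *$x$-order* lists the strands by decreasing $p_e$, and the *$y$-order* lists them by decreasing $q_e$.

A *model* is a space $V=\bigoplus V_e$ with $\dim V_e=a_e$, an operator $y$, and $y$-stable lattices $L\supset L'$ and $E=\bigoplus E_e$, such that:

- each $V^s=\bigoplus_{s_e=s}V_e$ is $y$-stable and pure of slope $s$;
- $L\approx E$ and $L'\approx\bigoplus x^{Tp_e}E_e$.

Suppose that
$$P=\bigcup P_e,\quad Q=\bigcup Q_e,\quad\text{where }P_e\text{ has }a_e\text{ parts }Tp_e+O(1)\text{ and }Q_e\text{ has }b_e\text{ parts }Tq_e+O(1).\tag{1}$$
Then *every module of types $P,Q$ is $L/L'$ for a model*. Indeed, if block $i$ belongs to $P_e$, Proposition 3.1(b) gives $p_e=\sigma_iq_{e'}$ for some $e'$. Separation forces $e'=e$, so $\sigma_i=s_e$.

In a model, let $y_e$ be the diagonal block of $y$ on $V_e$. Let $f_e\in k[[x]][y]$ be its characteristic polynomial. For a set $S$ of strands put $V_S=\bigoplus_{e\in S}V_e$ and
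$$\iota(S)=[\mathrm{pr}_SL:L'\cap V_S].$$
Call $S$ *upper* if $e\in S$, $s_{e'}=s_e$ and $p_{e'}>p_e$ imply $e'\in S$. Initial segments of either order are upper. If $e\notin S$ and both $S$ and $S\cup e$ are upper, put
$$\Lambda_e(S)=\mathrm{pr}_e(L\cap V_{S^c}),\qquad\Lambda'_e(S)=\mathrm{pr}_e(L'\cap V_{S\cup e}),\qquad M_e(S)=\Lambda_e(S)/\Lambda'_e(S).$$
The quotient makes sense because $\Lambda_e(S)\approx E_e$ and $\Lambda'_e(S)\approx x^{Tp_e}E_e$. Write $M_e^x$, respectively $M_e^y$, for $M_e(S)$ when $S$ is the set of predecessors of $e$ in the $x$-order, respectively the $y$-order.

**Proposition 3.2.** *In any model:*

*(a) $y_e$ is pure of slope $s_e$ and preserves $\Lambda_e(S)$ and $\Lambda'_e(S)$.*

*(b) The $x$-type of $L/L'$ is the union of the $x$-types of the $M_e^x$, whose parts are $Tp_e+O(1)$. Its $y$-type is the union of the $y$-types of the $M_e^y$, whose parts are $Tq_e+O(1)$.*

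*(c) $\dim M_e(S)=\iota(S\cup e)-\iota(S)$.*

*(d) Let $e,w\notin S$ be distinct, with $S$, $S\cup e$ and $S\cup w$ upper. Then $\Lambda_w(S\cup e)\subset\Lambda_w(S)$ and $\Lambda'_w(S)\subset\Lambda'_w(S\cup e)$. Both quotients are killed by $f_e(y_w)$ and are generated over $k[[x]]$ by $a_e$ elements.*

*Proof.* The block of $y$ from $V_{e'}$ to $V_e$ vanishes unless $s_e=s_{e'}$. Call it *upward* if $p_e>p_{e'}$ and *downward* if $p_e<p_{e'}$. Let $y^\flat$ be $y$ with its upward blocks deleted, and $y^\sharp$ be $y$ with its downward blocks deleted.

Since $y$ preserves $L'$, an upward block maps $E_{e'}$ into $x^{T-O(1)}E_e$. So $y^\flat$ preserves $L$. A downward block maps $x^{Tp_{e'}}E_{e'}$ into $x^{T+Tp_e}E_e$. So $y^\sharp$ preserves $L'$. For upper $S$, the operator $y^\flat$ preserves $V_{S^c}$, and $y^\sharp$ preserves $V_S$.

(a) On $V^s$ the characteristic polynomial of $y^\flat$ is $\prod_{s_e=s}f_e$. It agrees with that of $y$ modulo $x^{T-O(1)}$, so it has the same Newton polygon. Next, $\mathrm{pr}_e$ intertwines $y^\flat$ on $V_{S^c}$ with $y_e$, because its kernel $V_{(S\cup e)^c}$ is stable. Likewise it intertwines $y^\sharp$ on $V_{S\cup e}$ with $y_e$. This proves (a).

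(b) By Lemma 2.1, the lattice $\Gamma=y^\nu L$ satisfies $\Gamma\approx\bigoplus x^{\nu s_e}E_e$. Nonzero blocks join only strands of equal slope, so
$$(y-y^\flat)\Gamma\subset x^{T-O(1)}\Gamma\subset x\,y\Gamma.$$
Nakayama's lemma gives $y^\flat\Gamma=y\Gamma$. By induction, $y^\nu L=(y^\flat)^\nu L$ for all $\nu\ge0$. As $y^\flat$ is invertible and triangular for the $y$-order, $\mathrm{gr}_e(y^\nu L)=y_e^\nu\,\mathrm{gr}_eL$ in that order.

Choose $e$ with $Tq_e$ nearest to $\nu$. Then $Tp_i-\nu s_i=s_i(Tq_i-\nu)$ is at least $T/2\alpha$ for $i$ before $e$, and at most $-T/2\alpha$ for $i$ after $e$. So Lemma 2.2 applies to $y^\nu L$ and $L'$. It says that the rank of $y^\nu$ on $L/L'$ is the sum of the ranks of $y_i^\nu$ on the $M_i^y$. This proves the assertion about the union. The sizes of the parts follow from $\Lambda'_e(S)\approx y_e^{Tq_e}\Lambda_e(S)$. For $x$, apply Lemma 2.2 in the same way to $x^\nu L$ and $L'$ in the $x$-order.

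(c) The lattice $\mathrm{pr}_{S\cup e}L$ meets $V_e$ in $\Lambda_e(S)$ and projects onto $\mathrm{pr}_SL$. The lattice $L'\cap V_{S\cup e}$ meets $V_S$ in $L'\cap V_S$ and projects onto $\Lambda'_e(S)$. Now use additivity of length.

(d) The inclusions are clear. Via $\mathrm{pr}_w$, the first quotient is an image of $(L\cap V_{S^c})/(L\cap V_{(S\cup e)^c})$ with the operator $y^\flat$. The second is an image of $(L'\cap V_{S\cup e\cup w})/(L'\cap V_{S\cup w})$ with the operator $y^\sharp$. Via $\mathrm{pr}_e$, each of these is a lattice in $V_e$ with the operator $y_e$. Apply the Cayley–Hamilton theorem. ∎

## 4. Proof of Theorem 2

In three-dimensional matching we are given disjoint sets $X_1,X_2,X_3$ of equal size and $n$ distinct triples in $X_1\times X_2\times X_3$. We ask whether some of the triples cover every element exactly once. This is NP-complete even if each element lies in at most three triples [GJ, problem SP1]. We may assume that each lies in at least one.

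Call the elements $e$ and the triples $\tau$ *items*. There are at most $4n$ items. Choose distinct primes $q_0$ and $q_\tau$, all greater than $4n^2$ and of size $O(1)$. Give the items the weights
$$p_e=\mu_e\prod_{\tau\ni e}q_\tau,\qquad p_\tau=\sum_{e\in\tau}p_e.$$
Choose the positive integers $\mu_e=O(1)$ so that:

- $p_e\equiv1,\ 1,\ -2\pmod{q_0}$ for $e\in X_1,X_2,X_3$ respectively;
- $q_\tau$ divides only the weights of $\tau$ and of its three elements.

The first requirement fixes $\mu_e$ modulo $q_0$. The second forbids at most $4n^2$ nontrivial linear congruences modulo the primes $q_\tau$. So we may choose each $\mu_e$ in turn among the first $4n^2+1$ positive members of its residue class, violating each congruence when its last variable is chosen.

Introduce a *bin* $\tau$ of capacity $p_\tau$ for each triple, and a bin $0$ of capacity $p_0=\sum_ep_e$. Let $P$ have a part $Tp_i$ for each item $i$. Let $Q$ have $p_j/q_j$ parts equal to $Tq_j$ for each bin $j$. Call an assignment of items to bins *valid* if it fills every bin exactly, and $q_j\mid p_i$ whenever item $i$ is in bin $j$.

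Given a valid assignment, take the direct sum of the modules $k[x]/(x^{Tp_i})$ with $y=x^{p_i/q_j}$. It has types $P,Q$. Conversely, if $P,Q$ commute, Proposition 3.1(b) gives an assignment that fills every bin exactly, with $p_i/q_j=\sigma_i$. The denominator of $\sigma_i$ is at most $4n<q_j$, so the assignment is valid.

In a valid assignment no element goes to bin $0$, and bin $\tau$ receives either the item $\tau$ alone or exactly its three elements. This gives a matching. Conversely, given a matching, put the elements of each chosen triple $\tau$ in bin $\tau$ and the item $\tau$ in bin $0$. Put every other item $\tau$ in its own bin. This assignment is valid.

This proves NP-hardness. Over a finite field the two matrices form a certificate. ∎

## 5. The partitions in Theorem 1

### From equations to tests on power series

An *incidence system* consists of subsets $I_0,I_1\subset\{1,\dots,n\}^2$. A solution over $k$ consists of nonzero vectors $u_i,v_j\in k^3$ with $u_i\cdot v_j=0$ for $(i,j)\in I_0$ and $u_i\cdot v_j\ne0$ for $(i,j)\in I_1$.

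**Lemma 5.1** (von Staudt). *From $\mathcal S$ one can compute in polynomial time an incidence system that is solvable over exactly the same fields.*

*Proof.* With auxiliary unknowns, reduce to equations of the forms $z=1$, $z+z'=z''$ and $zz'=z''$. Regard the $u_i$ as points and the $v_j$ as lines in the projective plane.

Start with four points and six joining lines, each line containing exactly two of the points. In suitable coordinates the points are $(0,0)$, $(1,1)$, and the points at infinity of the two axes. For each unknown add a point on the horizontal axis and off the line at infinity. It has the form $(z,0)$. Joins and meets that never degenerate construct $(z,z)$, $(z,z')$, $(0,z)$ and $(1,z)$. Each equation is now one incidence:

- $z=1$: the point $(z,0)$ is on the vertical line through $(1,1)$;
- $z+z'=z''$: the point $(z',z'')$ is on the line through $(0,z)$ parallel to the diagonal;
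- $zz'=z''$: the point $(z',z'')$ is on the line through $(0,0)$ and $(1,z)$.

Add unconstrained points or lines to make their numbers equal. ∎

Fix this incidence system. Put $W=5(n+1)$ and $m_0=W(n+1)$. A series in $1+\varepsilon k[[\varepsilon]]$ *passes the test* $(j,m)$, where $0\le j<m$, if its truncation modulo $\varepsilon^m$ has degree exactly $j$. Define two lists of tests.

- $\mathcal T$ consists of $(0,W)$, followed by $(Wj+2,\,Wj+W)$ for $j=1,\dots,n$. Its last test is $(Wn+2,\,m_0)$.
- $\mathcal T'$ consists of $(0,5)$; the tests $(5i+2,\,5i+5)$ for $1\le i\le n$; the tests $(Wj+5i+1,\,Wj+5i+3)$ for $(i,j)\in I_0$; and the tests $(Wj+5i+2,\,Wj+5i+3)$ for $(i,j)\in I_1$.

All these tests have $m\le m_0$. Call $k$ *large* if $|k|>T$. Over a large field, a nonzero polynomial of degree $O(1)$ takes a nonzero value.

**Lemma 5.2.** *(a) Suppose that $\psi$ passes $\mathcal T$, that $\chi$ passes $\mathcal T'$, and that $\chi\equiv\varphi\psi\pmod{\varepsilon^{m_0}}$ for a polynomial $\varphi$ of degree $5n+2$. Then the incidence system is solvable over $k$.*

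*(b) Suppose it is solvable over a large field $k$. Then there are polynomials $\varphi,\psi$ of degrees $5n+2$ and $Wn+2$, with constant terms $1$, such that $\psi$ passes $\mathcal T$ and $\chi=\varphi\psi$ passes $\mathcal T'$.*

*Proof.* (a) We have $\psi\equiv1$ and hence $\varphi\equiv\chi$ modulo $\varepsilon^W$. So the tests show that, modulo $\varepsilon^{m_0}$,
$$\varphi=1+\sum_{i=1}^n\varepsilon^{5i}(u_{i0}+u_{i1}\varepsilon+u_{i2}\varepsilon^2),\qquad\psi=1+\sum_{j=1}^n\varepsilon^{Wj}(v_{j2}+v_{j1}\varepsilon+v_{j0}\varepsilon^2),$$
with $u_{i2},v_{j0}\ne0$. The coefficient of $\varepsilon^{Wj+5i+2}$ in $\varphi\psi$ is $u_i\cdot v_j$. The remaining tests show that these vectors form a solution.

(b) Define $\varphi,\psi$ from a solution by the same formulas. All tests are passed provided that every $u_{i2}$ and $v_{j0}$ is nonzero, and $u_{i0}v_{j1}+u_{i1}v_{j2}\ne0$ for $(i,j)\in I_0$.

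We may replace $(u_i,v_j)$ by $(\gamma u_i,\gamma^{-\mathsf T}v_j)$ for $\gamma\in GL_3(k)$. Each required inequality holds for some $\gamma$, since $GL_3(k)$ is transitive on nonzero vectors and on orthogonal pairs of nonzero vectors. After clearing denominators, the product of these conditions is a nonzero polynomial of degree $O(1)$ in $\gamma$. So they can be met simultaneously. ∎

### The strands

Put
$$\rho=|\mathcal T|+|\mathcal T'|+1,\quad D=2\rho+1,\quad A=4m_0D+1,\quad B=A+D,\quad\delta=\tfrac12(A-1)(B-1).$$
Then $\gcd(A,B)=1$. There are two strands $w,w'$ of type $(B,A)$, called *registers*. They will store $\psi$ and $\chi$. The other strands are *probes*, and each probe $e$ has a *depth* $m_e$.

- A *guard* is a probe of type $(1,1)$ and depth $A$.
- A *filler* is a probe of type $(1,1)$ and depth $1$.
- The *round* of a test $(j,m)$ consists of a *padding probe* of type $(J,J+1)$, where $J=B-j$, followed if $j>0$ by a *data probe* of type $(j,j)$. Both have depth $m$.

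Number the probes $1,\dots,r$ in the following sequence.

1. First come $\delta$ fillers.
2. Next come the rounds of $\mathcal T$, each preceded by a guard. Let $t$ be the final data probe. It has type $(Wn+2,Wn+2)$ and depth $m_0$.
3. Probe $t+1$ is a data probe of type $(5n+2,5n+2)$. Probe $t+2$ is a padding probe with $J=B-m_0+1$. Both have depth $m_0$. We call $t,t+1,t+2$ the *linking round*.
4. Then comes a guard, and then the rounds of $\mathcal T'$, each followed by a guard.
5. Last come $\delta$ fillers.

There are $\rho$ rounds, and $\sum a_e=B$ in each. Probe $t$ belongs to two rounds. Every padding probe has $J\ge B/2>m_0$.

**Lemma 5.3.** *One can compute multipliers $\ell_e=O(1)$ for which the strands are separated and the two orders are*
$$x\text{-order: }1,\dots,t,\ w,\ t+1,\dots,r,\ w';\qquad y\text{-order: }w,\ 1,\dots,t-1,\ w',\ t,\dots,r.$$

*Proof.* Choose the multipliers one at a time. At each step, separation excludes fewer than $Z=2\alpha\beta(r+2)+1$ values. Put $G=(Z+1)B$. An open interval of length $G$ contains at least $Z$ multiples of any positive integer $\le B$.

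Set $p_{r+1}=H=2GrA$. For $e=r,\dots,1$ choose $q_e\in(p_{e+1}+G,\,p_{e+1}+2G)$. Every probe has $p_e\ge q_e$. Only the $\rho$ padding probes have slope different from $1$, and their slopes are at most $1+2/B$. Since $B-2\rho=A+1$,
$$p_1\le(H+2Gr)(1+2/B)^\rho\le H\,\frac{A+1}{A}\cdot\frac{B}{B-2\rho}=\frac{HB}{A}.$$
Finally choose $p_w\in(p_{t+1},q_t)$ and $q_{w'}\in(p_t,q_{t-1})$. Then $q_w>HB/A\ge q_1$ and $p_{w'}<H<p_r$. ∎

### The partitions

For a probe put $c_e=2m_ea_e$. Let $\tilde m_e=m_e$ for $e\ne t$, and $\tilde m_t=2m_t$. Write
$$\mathrm{St}(c,j)=(c+j-1,\ c+j-3,\ \dots,\ c-j+1).$$
Define $P=\bigcup P_e$ and $Q=\bigcup Q_e$ by the following table, in which exponents on parts denote multiplicities.

| strand | $P_e$ | $Q_e$ |
|---|---|---|
| probe of type $(j,j)$ | $\mathrm{St}(Tp_e+2\tilde m_e,\,j)$ | $\mathrm{St}(Tq_e,\,j)$ |
| probe of type $(J,J+1)$ | $((Tp_e+2m_e)^J)$ | $((Tq_e)^{J+1})$ |
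| $w$ | $(Tp_w+A,\,(Tp_w)^{B-1})$ | $[\,\lvert P_w\rvert+c_1+\dots+c_t\,]^A$ |
| $w'$ | $[\,\lvert Q_{w'}\rvert-c_t-\dots-c_r\,]^B$ | $(Tq_{w'}+B,\,(Tq_{w'})^{A-1})$ |

For a probe, $|P_e|-|Q_e|$ equals $c_e$ if $e\ne t$, and $2c_t$ if $e=t$. So $P$ and $Q$ have the same size $N\ge T$. They satisfy (1), do not depend on the field, and are computable in polynomial time, with $N$ polynomially bounded.

## 6. Commuting matrices give a solution

Let $k$ be any field over which $P$ and $Q$ commute, and take a model of a module of these types. For a monic polynomial $f=\sum f_{ij}x^iy^j$ of degree $a$ in $y$, put
$$\kappa_f(\varepsilon)=\sum_if_{i,a-i}\,\varepsilon^i.$$
We will show that $\psi=\kappa_{f_w}$, $\chi=\kappa_{f_{w'}}$ and $\varphi=\kappa_{f_{t+1}}$ satisfy Lemma 5.2(a).

### The curve of a register

Let $f$ be monic of degree $B$ and pure of slope $A/B$, as $f_w$ and $f_{w'}$ are. Its monomials satisfy $iB+jA\ge AB$. Since $\gcd(A,B)=1$, the ring $K[y]/(f)$ is a field, with a valuation given by
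$$\operatorname{val}x=B,\qquad\operatorname{val}y=A.$$
The monomials $x^iy^j$ with $0\le j<B$ have distinct values. The $y$-stable lattices in this field are the fractional ideals of $R/(f)$, and $[\Lambda:g\Lambda]=\operatorname{val}g$. The space of each register is one-dimensional over its field, and we identify the two.

**Lemma 6.1.** *Let $\Lambda_1\subset\Lambda_0$ be fractional ideals with cyclic quotient. Suppose the quotient is killed by some $h\in\mathfrak m$ with $\operatorname{val}h\le[\Lambda_0:\Lambda_1]$. Then both are principal.*

*Proof.* Comparing indices gives $\Lambda_1=h\Lambda_0$. Apply Nakayama's lemma. ∎

The next lemma turns a numerical condition into equations on the coefficients of $f$.

**Lemma 6.2.** *Let $1\le m\le m_0$, and let $g,g'\in R/(f)$ satisfy $\operatorname{val}g+\operatorname{val}g'=2mB$. Let $h\in\mathfrak m^B$ be monic of degree $B$ in $y$, and divisible in $R/(f)$ by $g$ and by $g'$. Then $\kappa_h\equiv\kappa_f\pmod{\varepsilon^m}$.*

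*Proof.* Write $\operatorname{val}g=\mu B+jA$ and $\operatorname{val}g'=\mu'B+j'A$ with nonnegative integer coefficients. Then $B$ divides $j+j'$, while $(j+j')A\le2mB<AB$. So $j=j'=0$ and $\mu+\mu'=2m$. By symmetry we may assume $m\le\mu\le2m$.

Represent $g$ by a polynomial of degree less than $B$ in $y$. Its monomial of least value is $x^\mu$. Every other monomial has value greater than $\mu B$, hence degree greater than $\mu$. Thus $g$ has initial form $x^\mu$ up to a scalar, and
$$x^\mu\in(g)+\mathfrak m^{\mu+1}.$$

Consider a monomial $x^iy^j$ of $f$ of degree $B-d$, with $d\ge1$. From $iB+jA\ge AB$ we get $iD\ge dA$, so $i\ge4m_0d\ge2\mu d$. This monomial therefore lies in $(g)+\mathfrak m^{B+d}$. Consequently $(f,g)=(\tilde f,g)$, where the initial form of $\tilde f$ is the degree $B$ part $F$ of $f$.

The forms $F$ and $x^\mu$ are coprime, so they generate the ideal of initial forms of $(\tilde f,g)$. This ideal contains the initial form of $h$. That form has degree $B$ and is monic in $y$, so it is congruent to $F$ modulo $x^\mu$. ∎

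### Reading the tests

By Proposition 3.2(b), $M_e^x$ has $x$-type $P_e$ and $M_e^y$ has $y$-type $Q_e$. By part (c), $\iota(S)=\sum_{e\in S}|P_e|$ if $S$ is an initial segment of the $x$-order. Likewise $\iota(S)=\sum_{e\in S}|Q_e|$ if $S$ is an initial segment of the $y$-order.

For the register $w$, put $S_i=\{1,\dots,i\}$ for $0\le i\le t$. Each $S_i$ is $x$-initial. The set $S_i\cup w$ is $y$-initial for $i<t$ and $x$-initial for $i=t$. So
$$\dim M_w(S_i)=|Q_w|-(c_1+\dots+c_i).$$

For $w'$, put instead $S_i=\{w,1,\dots,i\}$ for $t-1\le i\le r$. Here $S_{t-1}$ is $y$-initial, the later $S_i$ are $x$-initial, and every $S_i\cup w'$ is $y$-initial. So
$$\dim M_{w'}(S_i)=|Q_{w'}|-(c_t+\dots+c_i).$$

For either register, let $\Lambda_i\supset\Lambda'_i$ be its two lattices at $S_i$. The formulas above give
$$[\Lambda_{e-1}:\Lambda_e]+[\Lambda'_e:\Lambda'_{e-1}]=c_e.\tag{2}$$
By Proposition 3.2(d), $f_e$ kills both quotients. Call position $i$ *principal* if both $\Lambda_i$ and $\Lambda'_i$ are principal. We find three kinds of principal positions.

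*Both sides of a guard $e$.* Here $f_e=y-c(x)$ with $c$ of order one, so $\operatorname{val}f_e=A$. Each index in (2) is thus at most $A$, and their sum is $2A$. Both quotients are cyclic by Proposition 3.2(d). So Lemma 6.1 applies to both.

*Position $t$ of $w$.* The quotient $\Lambda_t/\Lambda'_t$ has $x$-type $P_w$. So $\Lambda'_t\subset x^{Tp_w}\Lambda_t$, with quotient isomorphic to $k[x]/(x^A)$ over $k[[x]]$. On it $y$ acts as a polynomial $c(x)$ without constant term, and $\operatorname{val}(y-c(x))=A$. Lemma 6.1 applies.

*Position $t-1$ of $w'$.* The lattice $\Lambda_{t-1}$ is free of rank $A$ over $k[[y]]$, and $\Lambda_{t-1}/\Lambda'_{t-1}$ has $y$-type $Q_{w'}$. So $\Lambda'_{t-1}\subset y^{Tq_{w'}}\Lambda_{t-1}$, with quotient $k[y]/(y^B)$. On it $x$ acts as a polynomial $c(y)$ without constant term. We have $\operatorname{val}(x-c(y))\le B$ because $A\nmid B$. Lemma 6.1 applies again.

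Thus every round of $\mathcal T$ lies between principal positions of $w$. The linking round and every round of $\mathcal T'$ lie between principal positions of $w'$.

Take a round of depth $m$, and let $f$ be the polynomial of its register. Across the round, $\Lambda$ changes to $g\Lambda$ and $\Lambda'$ changes to $g'^{-1}\Lambda'$, for some $g,g'\in R/(f)$. By (2), $\operatorname{val}g+\operatorname{val}g'=2mB$. The product $h=\prod f_e$ over the round kills both total quotients, so it is divisible by $g$ and by $g'$. Each probe has slope at least one, so $f_e\in\mathfrak m^{a_e}$. Lemma 6.2 now gives
$$\kappa_f\equiv\prod_{e\text{ in the round}}\kappa_{f_e}\pmod{\varepsilon^m}.$$

A padding probe has slope greater than one, so $\kappa_{f_e}=1$. A data probe of type $(j,j)$ has slope one, so $\kappa_{f_e}$ has degree exactly $j$. Hence $\psi$ passes $\mathcal T$, $\chi$ passes $\mathcal T'$, and $\deg\varphi=5n+2$. The two rounds containing $t$ give
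$$\psi\equiv\kappa_{f_t},\qquad\chi\equiv\kappa_{f_t}\varphi\pmod{\varepsilon^{m_0}}.$$
By Lemmas 5.2(a) and 5.1, $\mathcal S$ has a solution in $k$.

## 7. A solution gives commuting matrices

Suppose now that $|k|>N$ and that $\mathcal S$ has a solution in $k$. Take $\varphi,\psi,\chi$ from Lemma 5.2(b). We will construct a model with types $P,Q$. The first lemma is a version of the strong Lefschetz property in two variables.

**Lemma 7.1.** *Let $f\in R$ have initial form $F$ of degree $j\ge1$, coprime to $xy$, and let $c\ge j$. Let $U$ be a form of degree $j-1$ outside a certain hypersurface of degree at most $3j^2$. Then $U$ is coprime to $F$, and both $x$ and $y$ have type $\mathrm{St}(c,j)$ on $R/(f,\,x^{c-j+1}U)$.*

*Proof.* Coprimality is the nonvanishing of a resultant. Assume it, and put $G=x^{c-j+1}U$. The associated graded ring of $R/(f,G)$ is $C=k[x,y]/(F,G)$. It has Hilbert function $1,2,\dots,j,\dots,j,\dots,2,1$ and top degree $c+j-2$.

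For $1\le i\le j$, require that $x^{c+j-2i}:C_{i-1}\to C_{c+j-1-i}$ be bijective. On setting $x=1$, this says that
$$1,\ y,\ \dots,\ y^{i-1},\ G,\ yG,\ \dots,\ y^{j-i-1}G$$
is a basis of $k[y]/(F(1,y))$. This holds for $G=x^{c-i}y^i$, and every form of degree $c$ is congruent modulo $F$ to some $x^{c-j+1}U$. So the requirement is the nonvanishing of a nonzero determinant of degree at most $j$ in $U$. The same is true with $x$ and $y$ exchanged.

Under these $2j$ requirements, the graded $x$-strings of $C$ start in degrees $0,\dots,j-1$ and are symmetric about the middle degree. So $C$ has $x$-type $\mathrm{St}(c,j)$.

The rank of $x^\nu$ on $R/(f,G)$ is at least its rank on $C$. For every $d$ it is at most $\dim C_{<d}+\dim C_{\ge d+\nu}$. Take the least $d\ge0$ with $2d+\nu\ge c+j-2$. Then $x^\nu$ is injective on $C_{<d}$ and maps $C_{\ge d}$ onto $C_{\ge d+\nu}$, so the two bounds agree. The argument for $y$ is the same. ∎

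### The curves

Define polynomials $f_e$ as follows, with scalars $\lambda_e\ne0$.

| strand | $f_e$ |
|---|---|
| $w$ | $y^B\psi(x/y)-\lambda_ex^A$ |
| $w'$ | $y^B\chi(x/y)-\lambda_ex^A$ |
| guard or filler | $y-\lambda_ex$ |
| padding probe | $y^J-\lambda_ex^{J+1}$ |
| data probe of type $(j,j)$ | $y^j\kappa(x/y)-\lambda_ex^{m_0}$ |

In the last row, $\kappa$ is the degree $j$ truncation of $\psi$ for a test of $\mathcal T$, and that of $\chi$ for a test of $\mathcal T'$. For probe $t+1$ it is $\varphi$.

Each $f_e$ is monic of degree $a_e$ and pure of slope $s_e$. Choose the $\lambda_e$ successively so that the $f_e$ are pairwise coprime over $K$. This is possible because each root of an earlier polynomial excludes at most one value. The pairwise resultants are then nonzero polynomials in $x$ of degree $O(1)$.

Put $R_e=R/(f_e)$, $V_e=K[y]/(f_e)$ and $V=\bigoplus V_e$. For a probe put $N_e=R/(f_e,x^{m_e})$, which has dimension $c_e/2$.

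### Lattices on each strand

We pass from the $y$-order to the $x$-order by adjacent transpositions, called *crossings*. First $w$ crosses $1,\dots,t-1$. Then $w'$ crosses $t$, and then $w$ crosses $t$. Finally $w'$ crosses $t+1,\dots,r$.

We give each strand a pair $(\Lambda,\Lambda')$ of $y$-stable lattices, which changes at each of its crossings according to the following rule.

> $(*)$ When a register crosses probe $e$, the probe's $\Lambda$ grows and its $\Lambda'$ shrinks. The register's $\Lambda$ shrinks and its $\Lambda'$ grows. All four quotients are isomorphic to $N_e$.

*Probes.* Start with $(R_e,G_eR_e)$. At each crossing replace $(\Lambda,\Lambda')$ by $(x^{-m_e}\Lambda,\,x^{m_e}\Lambda')$.

For a padding probe take $G_e=x^{Tp_e}$, which is a scalar multiple of $y^{Tq_e}$ in $R_e$. For a probe of type $(j,j)$ take $G_e=x^{Tp_e-j+1}U$, where $U$ satisfies Lemma 7.1 for both $c=Tp_e$ and $c=Tp_e+2\tilde m_e$. In both cases the first quotient $\Lambda/\Lambda'$ has $y$-type $Q_e$, and the last has $x$-type $P_e$.

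*Registers.* Let $\omega\in\{w,w'\}$. Before and after each guard and each round, its two lattices will be principal.

At a guard $e$, replace $(\Lambda,\Lambda')$ by $(f_e\Lambda,\,f_e^{-1}\Lambda')$. This satisfies $(*)$ because $(f_\omega,f_e)=(x^A,f_e)$.

Across a round of depth $m$, replace $(\Lambda,\Lambda')$ by $(x^m\Lambda,\,x^{-m}\Lambda')$. The tests and the identity $\chi=\varphi\psi$ give $f_\omega\equiv\prod f_e\pmod{x^m}$, with the product taken over the round. Each $f_e$ is a nonzerodivisor modulo $x^m$. So partial products filter $R_\omega/x^mR_\omega$ with the quotients $N_e$, in any desired order. These filtrations supply the intermediate lattices required by $(*)$.

For the fillers, let $\tilde R$ be the valuation ring of $V_\omega$, and let $\mathfrak c=\{\operatorname{val}\ge2\delta\}$. The semigroup generated by $A$ and $B$ has exactly $\delta$ gaps, all less than $2\delta$. Hence $\mathfrak c\subset R_\omega\subset\tilde R$, and both indices are $\delta$. A filler has $N_e=k$. So composition series let the first $\delta$ fillers take $w$ from $(g\tilde R,\,g'\mathfrak c)$ to $(gR_w,\,g'R_w)$. Likewise the last $\delta$ fillers take $w'$ from $(gR_{w'},\,g'R_{w'})$ to $(g\mathfrak c,\,g'\tilde R)$.

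Normalize so that $w$ ends with $(R_w,\,x^{Tp_w}yR_w)$ and $w'$ starts with $(R_{w'},\,y^{Tq_{w'}}xR_{w'})$. Since $R_w/(y)=k[x]/(x^A)$ and $R_{w'}/(x)=k[y]/(y^B)$, these two quotients have $x$-type $P_w$ and $y$-type $Q_{w'}$ respectively.

The first quotient of $w$ and the last quotient of $w'$ are cyclic modules over the valuation rings. On such a module of dimension $d$, the ranks of $y^\nu$ and $x^\nu$ are $(d-\nu A)_+$ and $(d-\nu B)_+$. Counting dimensions by $(*)$, these quotients have $y$-type $Q_w$ and $x$-type $P_{w'}$ respectively.

So for every strand, the first quotient has $y$-type $Q_e$ and the last has $x$-type $P_e$. At every stage,
$$\Lambda\approx R_e,\qquad\Lambda'\approx x^{Tp_e}R_e.\tag{3}$$

### Gluing

A *list* is a sequence of $y$-stable lattices in distinct spaces $V_e$. A $y$-stable lattice $\Gamma$ in the sum of these spaces *realizes* the list if the terms of the list are the $\mathrm{gr}_e\Gamma$ for that order. Write $\mathcal A\sim\mathcal B$ if one lattice realizes both lists.

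**Lemma 7.2.** *(a) If $\Lambda\supset\Lambda_1$ and $\Omega\supset\Omega_1$ lie on different strands and have isomorphic quotients, then $(\Lambda,\Omega_1)\sim(\Omega,\Lambda_1)$.*

*(b) Suppose $\mathcal A\sim\mathcal B\Lambda$ and $\Lambda\mathcal C\sim\mathcal D$, where $\Lambda$ is a single lattice and $\mathcal B,\mathcal C$ involve disjoint sets of strands. Then $\mathcal{AC}\sim\mathcal{BD}$.*

*Proof.* (a) Take the fibre product of $\Lambda$ and $\Omega$ over their common quotient.

(b) Let $V',V'',V'''$ be the spaces of $\mathcal B,\Lambda,\mathcal C$. Let $\Gamma\subset V'\oplus V''$ and $\Delta\subset V''\oplus V'''$ realize the two hypotheses. Then $\Gamma\cap V''=\Lambda=\mathrm{pr}''\Delta$.

Choose $\gamma=(\gamma_1,\dots,\gamma_a)\in\Gamma^a$ lifting a $k[[x]]$-basis of $\mathrm{pr}'\Gamma$. There is a matrix $Y$ over $k[[x]]$ with $(y-Y)\gamma\in\Lambda^a$. Choose $\eta\in(V''')^a$ with $(y-Y)\gamma+\eta\in\Delta^a$.

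The determinant of $y-Y$ is the characteristic polynomial of $y$ on $V'$. By coprimality, $y-Y$ is therefore invertible on $(V''')^a$. Put $\tilde\gamma=\gamma+(y-Y)^{-1}\eta$. Then $(y-Y)\tilde\gamma\in\Delta^a$, so the lattice $\Delta+\sum k[[x]]\tilde\gamma_i$ is $y$-stable. It projects onto $\Gamma$ and meets $V''\oplus V'''$ in $\Delta$. Hence it realizes both $\mathcal{AC}$ and $\mathcal{BD}$. ∎

Apply the lemma to the lattices $\Lambda$. We write only the names of the strands; each carries its lattice at the relevant stage. Put $I=(1,\dots,t-1)$ and $I'=(t+1,\dots,r)$.

By $(*)$ and part (a), each crossing gives a relation $\omega e\sim e\omega$. Repeated use of (b) gives $wI\sim Iw$ and $w'I'\sim I'w'$. From $tw\sim wt$ and $tw'\sim w't$, part (b) gives $tww'\sim ww't$. Two more applications give $wIw't\sim Itww'$ and then
$$w\,I\,w'\,t\,I'\ \sim\ I\,t\,w\,I'\,w'.$$
These are the $y$-order and the $x$-order. So there is a $y$-stable lattice $L\subset V$ for which $\mathrm{gr}_eL$ is the first $\Lambda$ of strand $e$ in the $y$-order, and the last $\Lambda$ in the $x$-order.

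For the lattices $\Lambda'$, rule $(*)$ and part (a) give the same crossing relations with each list reversed. Statement (b) is unchanged when all lists are reversed. So there is a $y$-stable lattice $L'$ for which $\mathrm{gr}^eL'$ is the first $\Lambda'$ in the $y$-order, and the last $\Lambda'$ in the $x$-order.

The bound on resultants shows that $x^{O(1)}\mathrm{pr}_e$ is a polynomial in $y$ over $k[[x]]$. Hence any $y$-stable lattice in $V$ is $\approx$ the sum of its graded pieces, in any order. By (3),
$$L\approx\bigoplus R_e,\qquad L'\approx\bigoplus x^{Tp_e}R_e.$$
In particular $L'\subset L$, and we have a model. Its modules $M_e^y$ and $M_e^x$ are the first and last quotients of strand $e$. By Proposition 3.2(b), $L/L'$ has $x$-type $P$ and $y$-type $Q$. This completes the proof of Theorem 1. ∎
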